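\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\overline{\mathbb{Q}}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\ep}{\epsilon_v}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\td}{trdeg}

\title{Erd\H{o}s's problem on distinct circumradii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s asked how many different radii must occur among the circles through triples of $n$ points in the plane, when no three points are collinear and no four are concyclic. We show that the answer is $n^{2+o(1)}$.

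The lower bound holds whenever every line and circle contains $n^{o(1)}$ of the points, and it is attained by the circles through a single point of the set.

The proof studies pairs of triangles with equal circumradius. If there are too many such pairs, then they sweep out algebraic correspondences between points of small height. We show that the slopes of these correspondences are too constrained to preserve the circumradius.
\end{abstract}

\section{Introduction}

The notations $X\ll Y$, $Y\gg X$ and $X=O(Y)$ say that $|X|$ is at most a constant multiple of $Y$. We write $\log^+x=\max(0,\log x)$.

\subsection{Distances and radii}

Many problems of Erd\H{o}s ask how few values a geometric quantity can take on a set of $n$ points in the plane. Guth and Katz \cite{GK} proved that there are $\gg n/\log n$ distinct distances, and it was recently shown in \cite{OAI} that almost every point determines $n^{1-o(1)}$ of them. For triples, Rudnev \cite{Ru} obtained $\gg n^2$ congruence classes of triangles in sets that are not concentrated on a line. Bhowmick, Roche-Newton and Warren \cite{BRW} obtained $n^{1+c}$ distinct angles, for some $c>0$, in sets that are not almost contained in a line or circle.

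Our subject is the circumradius. Say that a set is in \textbf{general position} if it has no three points on a line and no four on a circle. Let $r(n)$ be the least number of distinct circumradii of triangles spanned by $n$ points in general position. Erd\H{o}s \cite{Er} asked for an estimate of $r(n)$; this is Problem 831 in the list \cite{Bl}. A companion question, about subsets in which all the circumradii differ, is treated in \cite{MR}.

At most two circles of a given radius pass through two given points, and so $r(n)\ge (n-2)/2$. We know of no published lower bound of larger order.

\subsection{Statement of results}

For a finite set $P\subseteq\mathbb{R}^2$ and a point $a\in P$, let $\mathcal{R}_a(P)$ be the set of radii of circles passing through $a$ and two further points of $P$.

\begin{theorem}\label{thm:pinned}
Let $0<s<1$, and let $n$ be large in terms of $s$. If $P$ is a set of $n$ points in $\mathbb{R}^2$ with at most $n^{s/10}$ on any line or circle, then $|\mathcal{R}_a(P)|>n^{2-s}$ for some $a\in P$.
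\end{theorem}

Together with a construction of Erd\H{o}s, F\"uredi, Pach and Ruzsa \cite{EFPR}, this determines the exponent in Erd\H{o}s's problem.

\begin{theorem}\label{thm:main}
$n^{2-o(1)}\le r(n)\le n^2e^{O(\sqrt{\log n})}$.
\end{theorem}

The proof uses a limiting argument and gives no rate for the $o(1)$, which leaves the following open.

\begin{question}
Is $r(n)\gg n^2$? Does $r(n)/n^2$ tend to infinity?
\end{question}

We take from \cite{OAI} the idea of moving the configuration into a number field and grouping the coordinates $x\pm iy$ into cells at every place. Our way of choosing cells combines dependent random choice \cite{FS} with a conditioning argument of the kind used in \cite{RT}. The limit objects are examples of globally valued fields \cite{BDHS}. Lemma \ref{lem:transfer} is a version of the equidistribution of small points \cite{SUZ,Yu}, which we prove directly. The use of tangency in Lemma \ref{lem:slopes} is modelled on work on Zilber's trichotomy \cite{HZ}.

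Section \ref{sec:background} collects background. Section \ref{sec:rectangles} turns a counterexample to Theorem \ref{thm:pinned} into two generic triangles with equal circumradius and small vertices. Section \ref{sec:small} studies algebraic relations between small points, and Section \ref{sec:derivations} contains two algebraic facts about the circumradius. The theorems are deduced in Section \ref{sec:proofs}.

\section{Background on inversion and heights}\label{sec:background}

Here we fix coordinates and state the two arithmetic theorems that we quote. A general reference for heights is \cite{BG}.

\subsection{Inversion}

For a point $b=(x,y)$ put $z_b=x+iy$ and $w_b=x-iy$. Given a point $a$, which we call the \textbf{pin}, put
\[
Z_b=\frac1{z_b-z_a},\qquad W_b=\frac1{w_b-w_a}.
\]
In either system of coordinates, lines and circles are the curves of degree at most one in each variable. For a triangle $abc$ write
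\[
p=Z_b-Z_c,\qquad q=W_b-W_c,\qquad N=Z_bW_c-Z_cW_b,\qquad \rho=\frac{N^2}{pq}.
\]
Note that $N=W_bp-Z_bq=W_cp-Z_cq$. The formula $R=|ab||bc||ca|/(4\,\mathrm{area})$ for the circumradius gives $\rho=-1/R^2$.

\subsection{Heights}

The absolute values $|\cdot|_v$ of a number field $L$ are normalised to extend the usual ones on $\mathbb{Q}$. We write $\int_v$ for the sum over places with weights $[L_v:\mathbb{Q}_v]/[L:\mathbb{Q}]$. Put $\ep=1$ at archimedean places and $\ep=0$ elsewhere. Then $\int_v\ep=1$, and the product formula says that $\int_v\log|x|_v=0$ for $x\ne0$.

The height of a projective point is $h(x_0:\dots:x_l)=\int_v\log\max_i|x_i|_v$. The \textbf{joint height} of $x_1,\dots,x_l$ is $h(1:x_1:\dots:x_l)$, and $h(x)=h(1:x)$. The height $h(U)$ of a subspace $U\subseteq\QQ^D$ is that of its Pl\"ucker vector, with Euclidean norms at the archimedean places. It satisfies
\begin{gather*}
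h(U^\perp)=h(U),\qquad h(U+U')\le h(U)+h(U'),\\
h(U\otimes U')=h(U)\dim U'+h(U')\dim U.
\end{gather*}

\begin{theorem}[Absolute Siegel lemma; \cite{Zh}, {\cite[Lemme 4.7]{DP}}]\label{thm:siegel}
A subspace $U\subseteq\QQ^D$ of dimension $m\ge1$ contains a non-zero vector of projective height at most $h(U)/m+\log m+1$.
\end{theorem}

\begin{corollary}\label{cor:siegel}
A system of at most $D/2$ linear forms in $D$ variables, each of height at most $X$, has a non-trivial zero of projective height at most $X+2\log D+1$.
\end{corollary}

\begin{theorem}[Bombieri--Zannier \cite{BZ}]\label{thm:BZ}
For each $D$ there is $\varepsilon>0$ with the following property. An irreducible curve of degree at most $D$ in $(\QQ^\times)^2$ that is not a coset of a subtorus has at most $1/\varepsilon$ points $(x,y)$ with $h(x)+h(y)\le\varepsilon$.
\end{theorem}

\subsection{Heights in an ultrapower}

Fix a sequence of real numbers $H\ge1$ and a non-principal ultrafilter on its index set. We suppress the index. Limits and the phrase `almost all' refer to the ultrafilter. On the ultrapower of $\QQ$ define $\hh=\lim h/H$. The elements with $\hh<\infty$ form an algebraically closed field $\KK$, on which complex conjugation acts and preserves $\hh$. Finitely many elements of $\KK$ are represented in a number field at each index, and so we may estimate $\hh$ place by place.

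Regard the ultrapower as a field with conjugation and with the predicates $h(x_0:\dots:x_l)\le rH$ for $r\in\mathbb{Q}$. A \textbf{base} is a field $K_0=\KK\cap\mathcal{M}$, where $\mathcal{M}$ is a countable elementary substructure. It is algebraically closed and stable under conjugation. When Theorem \ref{thm:siegel} is applied to a subspace defined over $K_0$, the vector can be taken over $K_0$. We use two more standard consequences of elementarity and saturation; the second is the existence of coheir sequences.

\begin{enumerate}
\item[(B1)] Let $V$ be the locus over $K_0$ of a tuple $x$ from $\KK$, and let $g_1,\dots,g_r$ be rational maps over $K_0$ from $V$ to projective spaces. The points $Q\in V(K_0)$ with $\hh(g_i(Q))\le\hh(g_i(x))+1$ for all $i$ are Zariski dense in $V$.
\item[(B2)] Let $x$ be a generic $\KK$-point of a curve over $K_0$, and let $F\supseteq K_0$ be countable. For every $k$ there are $x_1,\dots,x_k$, each with the type of $x$ over $\mathcal{M}$, that are algebraically independent over $F$. They can be chosen so that every formula over $F$ which they satisfy is also satisfied by a tuple from $K_0$.
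\end{enumerate}

\begin{definition}
Let $M$ be a smooth projective curve over $K_0$. Two points $x,x'\in M(\KK)\setminus M(K_0)$ are \textbf{companions} if for every $\delta>0$ there is a non-constant $f\in K_0(M)$ with $\hh(f(x))\le\delta\deg f$ and $\hh(f(x'))\le\delta\deg f$. A point is \textbf{small} if it is its own companion.
\end{definition}

\section{Rectangles and pairs of triangles}\label{sec:rectangles}

This section extracts small points from a counterexample. A `rectangles lemma' finds a product set on which $\rho$ takes few values, and a `pairs lemma' passes to the limit.

Suppose that Theorem \ref{thm:pinned} fails for some $s$. Then there is a sequence of sets $P$ with $n=|P|\to\infty$, with at most $n^{s/10}$ points on any line or circle, and with $|\mathcal{R}_a(P)|\le n^{2-s}$ for all $a\in P$. For each $n$ these are first-order conditions on the coordinates, so we may assume that the coordinates are real algebraic. Note that
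\begin{equation}\label{eq:partners}
\text{given $a$, $b$ and $\rho\neq 0$, there are at most $2n^{s/10}$ choices of $c$.}
\end{equation}

For $a\ne b$ put $h_{ab}(c)=1+h\big((z_c-z_a)/(z_b-z_a)\big)$. Let $H$ be the largest of these numbers; this is the sequence used to define $\hh$. Let $H'$ be the least number for which some pair $(a,b)$ has $h_{ab}(c)\le H'$ for at least $n^{1-s/3}$ points $c$. After a similarity that pair has $z_a=0$ and $z_b=1$. Then $h(z_c)=h(w_c)\le H$ for all $c\in P$.

For a pin $a$ and a point $b\ne a$ define
\[
g_v(a,b)=\big|\log^+|Z_b|_v-\log^+|W_b|_v\big|,\qquad
\ell_v(a,b)=\big|\log|Z_b|_v\big|+\big|\log|W_b|_v\big|+\ep,
\]
and let both be zero if $b=a$. Both have integral $O(H)$. The circumradius detects $g_v$ in the following sense.

\begin{lemma}\label{lem:signal}
For distinct $a,b,c$ we have $g_v(a,b)\le\log^+|\rho|_v+3\ell_v(a,c)$.
\end{lemma}

\begin{proof}
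Write $g=g_v(a,b)$ and $\ell=\ell_v(a,c)$. We may assume that $g>\ell$ and, by symmetry, that $|Z_b|=e^g\max(1,|W_b|)$. Then $|Z_cW_b|<e^{-\ep}|Z_bW_c|$ and $|Z_c|\le|Z_b|$. Hence
\[
|N|\ge2^{-\ep}|Z_bW_c|,\qquad |p|\le2^{\ep}|Z_b|,\qquad |q|\le2^{\ep}\max(1,|W_b|)\max(1,|W_c|),
\]
and so $|\rho|\ge16^{-\ep}e^g|W_c|^2/\max(1,|W_c|)\ge e^{g-3\ell}$.
\end{proof}

\begin{lemma}[Rectangles lemma]\label{lem:rectangles}
There are integers $k_1<k_2<\cdots$ for which the following holds. For almost all $P$ we can choose a pin $a\in P$, sets $B,C\subseteq P$, a non-empty set $E\subseteq B\times C$ of pairs that form non-degenerate triangles with $a$, and two lists $(a_i)$, $(a_i')$, each consisting of distinct points of $P$ and of length tending to infinity, with these properties.
\begin{enumerate}
\item $|E|\ge|B||C|/2$, and $\rho$ takes $O(n^{-s/3}|E|)$ values on $E$.
\item $1+h(Z_b/Z_c)\gg H$ for all $(b,c)\in E$.
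\item For each fixed $j$ and almost all $P$, every $(b,c)\in E$ satisfies
\[
\int_v\max_{i\le k_j}g_v(a_i,b)\le2^{-j}k_jH,\qquad \int_v\max_{i\le k_j}g_v(a'_i,c)\le2^{-j}k_jH.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $H'/H\to0$. Let $B=C$ be the set of points with $h(z_b)\le H'$, and let both lists enumerate this set. Choose $a$ with $h(z_a)$ maximal, so that $h(z_a)\gg H$, and let $E$ consist of all non-degenerate pairs. Properties 1 and 3 are immediate. Property 2 holds because $z_a$ is a rational function of $z_b$, $z_c$ and $Z_b/Z_c$. From now on we assume that $H'\gg H$.

\emph{Step 1: labels.} Fix a place $v$ and a depth $t>0$, and put $r=e^{-t}$. If $v$ is finite, divide the $z$-line and the $w$-line into closed discs of radius $r$. If $v$ is archimedean, use a uniformly translated grid of squares of side $4r$ for $z$, and a fixed grid of side $r$ for $w$. Mark each $w$-cell independently with probability $1/2$. Each $z$-cell now gives a \textbf{label} $e$, with a rectangle $A_e\times B_e\subseteq P^2$. Here $B_e$ consists of the points in that $z$-cell whose $w$-cell is marked, and $A_e$ consists of those whose $w$-coordinate is at distance more than $r$ from every marked cell. Add the labels obtained by exchanging $z$ and $w$, and then the transposes of all the labels.

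Let $\mu$ be the measure on labels given by counting cells, averaging over the random choices, and integrating with respect to $dt$ and $\int_v$. Discard the labels with empty rectangle, and add one trivial label with rectangle $P^2$, depth $0$ and mass $H$. At given $(v,t)$ the following hold, where $I$ is the interval between $\log^+|Z_b|_v$ and $\log^+|W_b|_v$.
\begin{itemize}
\item The labels with $a\in A_e$ have total weight at most $4$.
\item The pair $(a,b)$ lies in none of the rectangles unless $a\ne b$ and $t$ is within $3\ep$ of $I$.
\item If $t\in I$ is further than $3\ep$ from the ends of $I$, then the labels containing $(a,b)$ have weight $\gg1$.
\end{itemize}
Thus the mass $G(a,b)$ of the labels containing $(a,b)$ satisfies $H\le G(a,b)\le\Lambda H$, for an absolute constant $\Lambda$.

Let $m=\lfloor\eta\log n\rfloor$, where $\eta>0$ is small in terms of $s$. In particular we require that $\Lambda^{2m}\le n^{s/8}$. Choose $(a,b)\in P^2$ with probability proportional to $G(a,b)^m$. Then choose labels $e_1,\dots,e_m$ independently from the normalised restriction of $\mu$ to the labels containing $(a,b)$. Call this law $\pi_m$. Its density is constant on its support, so given the labels, $(a,b)$ is uniform on the intersection $A\times B$ of their rectangles.

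Given $a$, let $(c,e_1',\dots,e_m')$ be an independent copy of $(b,e_1,\dots,e_m)$, with rectangle $A'\times C$. Given $a$ and all $2m$ labels, $(b,c)$ is uniform on $B\times C$. Given only $a$, the points $b,c$ are independent, and each takes any one value with probability at most $\Lambda^m/n$. So with probability $1-o(1)$ the triangle $abc$ is non-degenerate and $h_{ab}(c)\ge H'$, which is property 2.

\emph{Step 2: the fibres of $\rho$ remain large.} Put $\Phi_v=\log^+|\rho|_v+\EE[\ell_v(a,c)\mid a]$, so that $\int_v\Phi_v\ll H$. For a label $e$ at $(v,t)$ define
\[
\psi_{a,\rho}(e)=\frac{\mathbf{1}[a\in A_e]}{\Lambda_1H(1+t/\Phi_v)^2},
\]
reading $t/\Phi_v$ as $0$ for the trivial label. If $\Lambda_1$ is a large absolute constant then $\int\psi_{a,\rho}\,d\mu\le1$. We have $\log^+\big(1/(G(a,b)\psi_{a,\rho}(e_1))\big)\le\log\Lambda_1+2t/\Phi_v$. Given a non-degenerate triangle $abc$, Step 1 and Lemma \ref{lem:signal} show that the mean of $t/\Phi_v$ is
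\[
\ll\frac1H\int_v\frac{(g_v(a,b)+\ep)\,\ell_v(a,b)}{\Phi_v}
\ll\frac1H\int_v\ell_v(a,b)\left(1+\frac{\ell_v(a,c)}{\EE[\ell_v(a,c)\mid a]}\right),
\]
with $0/0=0$. The right side has expectation $O(1)$, since $b$ and $c$ are independent given $a$. The same holds for each of the $2m$ labels. Let $\Psi$ be the product of $\psi_{a,\rho}$ over all of them. By Markov's inequality, if $\eta$ is small then
\begin{equation}\label{eq:cheap}
G(a,b)^{-m}G(a,c)^{-m}\le n^{s/8}\Psi
\end{equation}
with probability at least $0.99$.

Let $\nu$ be the number of non-degenerate pairs in $B\times C$ with the same value of $\rho$ as $(b,c)$. Given $a$, the joint density of $\rho$ and the labels, at the observed outcome, is
\[
\mathcal{D}=\nu\,\Pr(b,c\mid a)\,G(a,b)^{-m}G(a,c)^{-m}.
\]
There are at most $n^{2-s}$ values of $\rho$, and $\Psi$ has integral at most $1$ for each of them. So the event $\mathcal{D}\le n^{7s/8-2}\Psi$ has probability at most $n^{-s/8}$. Combining this with \eqref{eq:cheap} and $\Pr(b,c\mid a)\le n^{s/8-2}$, we get $\nu\ge n^{s/2}$ with probability at least $0.98$.

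In that case $|B|\ge n^{s/3}$ by \eqref{eq:partners}. The law $\pi_m$ is invariant under transposition, so $|A|\ge n^{s/3}$ with probability at least $0.98$. The same is true of $A'$.

\emph{Step 3: one more label gives little information.} For a label $e$ put $\alpha_e=|A\cap A_e|/|A|$ and $\beta_e=|B\cap B_e|/|B|$. Then $\int\alpha_e\beta_e\,d\mu\le\Lambda H$. We claim that
\begin{equation}\label{eq:info}
\EE_{\pi_m}\int\alpha_e\beta_e\log(1/\alpha_e)\,d\mu\ll_\eta H.
\end{equation}
Work under $\pi_{m+1}$, and identify labels with their rectangles. The labels are independent and identically distributed given $(a,b)$. So the mutual information between $(a,b)$ and $e_i$, given the earlier labels, is non-increasing in $i$. These quantities sum to at most $2\log n$, and so the last is at most $2/\eta$.

Given $e_1,\dots,e_m$, the law of $(a,b)$ is proportional to $G$ on $A\times B$, so $a$ has entropy at least $\log(|A|/\Lambda)$. Given $e_{m+1}$ as well, it has entropy $\log(\alpha_{e_{m+1}}|A|)$. Hence $\EE_{\pi_{m+1}}\log(1/\alpha_{e_{m+1}})\le2/\eta+\log\Lambda$. The left side of \eqref{eq:info} equals this expectation multiplied by $\sum G^{m+1}/\sum G^m\le\Lambda H$, which proves the claim.

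Now order $A$ at random as $a_1,a_2,\dots$. By Step 1, $\int_v\max_{i\le k}g_v(a_i,b)$ is at most a constant multiple of one plus the mass of the labels containing some $(a_i,b)$ with $i\le k$. (Terms with $i>|A|$ are omitted.) Since
\[
\min(1,k\alpha)\le\sqrt k\,\alpha+\frac{2k}{\log k}\,\alpha\log(1/\alpha),
\]
its expectation is
\[
\ll1+\EE\int\beta_e\min(1,k\alpha_e)\,d\mu\ll_\eta\frac{kH}{\log k}.
\]
So if the $k_j$ grow fast enough, the first inequality in property 3 holds for all $j$ with probability at least $0.99$. We order $A'$ in the same way.

All the favourable events above occur together with probability more than $1/2$. Fix $a$, the labels and the orderings so that this remains true, and let $E$ be the set of favourable pairs. Each value of $\rho$ on $E$ is taken at least $n^{s/2}$ times on $B\times C$, which gives property 1.
\end{proof}

From now on $a,B,C,E$ denote the corresponding objects in the ultrapower. Let $b$ be a point of the plane that is not algebraic over a base $K_0$. If its locus over $K_0$ is a curve, we say that $b$ has one \textbf{factor}, namely $b$ itself, regarded as a point of the smooth projective model of that curve. If its locus is the plane, it has the two factors $Z_b,W_b\in\mathbb{P}^1$.

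\begin{lemma}[Pairs lemma]\label{lem:pairs}
There are a base $K_0$ containing $z_a$, and pairs $T_0$ and $T=(b,c)$ in $E$ with the same type over $\mathcal{M}$, such that the following hold with $F=\overline{K_0(T_0)}$.
\begin{enumerate}
\item $\rho(T)=\rho(T_0)$, and $b$ and $c$ are algebraically independent of each other over $K_0$.
\item $Z_b\notin F(W_b)$ and $W_b\notin F(Z_b)$, and likewise for $c$.
\item Every factor of $b$ and of $c$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $B$ and $C$ are infinite, by \eqref{eq:partners} and property 1 of Lemma \ref{lem:rectangles}. Give $B$, $C$ and $B\times C$ their uniform Loeb measures. Distinct irreducible curves have finite intersection, so only countably many have positive measure in $B$ or in $C$. Choose $K_0$ to contain the coordinates of infinitely many points on each such curve, of $a$ and the $a_i,a_i'$ for $i\in\mathbb{N}$, and of infinitely many points in each projection of $E$.

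Choose $T_0=(b_0,c_0)\in E$ outside the following null sets, of which there are countably many.

First, for each polynomial $S$ over $K_0$, exclude the pairs $(b,c)$ for which $S(\cdot,c)$ is non-zero and $b$ lies on a component of $S(\cdot,c)=0$ that has measure zero in $B$. This set has outer measure at most $(\deg S)/j$ for every $j$. Consequently every irreducible curve over $\overline{K_0(c_0)}$ through $b_0$ is defined over $K_0$. This says that $b_0$ and $c_0$ are independent over $K_0$.

Second, for each formula over $\mathcal{M}$, let $E'$ be the set of pairs in $E$ that satisfy it. Exclude the pairs in $E'$ whose value of $\rho$ is taken fewer than $n^{s/4}$ times on $E'$. There are $O(n^{s/4-s/3}|E|)$ of these.

By \eqref{eq:partners}, only $O(n^{s/5})$ pairs with a given value of $\rho$ have a point on a given line or circle. This remains true if the equation has complex coefficients, as we may take its real or imaginary part. So by saturation there is $T\in E$ with the same type and the same value of $\rho$ as $T_0$, such that neither $b$ nor $c$ lies on a line or circle over $F$. This gives property 1. If $Z_b\in F(W_b)$, then conjugation gives $W_b\in F(Z_b)$, and $b$ lies on a line or circle over $F$. The other cases of property 2 are the same.

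It remains to prove property 3, and it suffices to treat $b$. Let $k=k_j$, with $j\to\infty$.

Suppose that the locus of $b$ is a curve. By property 2, $z$ has degree at least two on it. Choose a $K_0$-point $b'$ in the first projection of $E$, different from $a_1,\dots,a_k$, and put
\[
u_i=\frac{w-w_{a_i}}{z-z_{a_i}},\qquad f=\sum_{i\le k}\frac{u_i}{u_i(b')}.
\]
For all but $O(1)$ values of $i$, the curve has a finite point with $z=z_{a_i}$ and $w\ne w_{a_i}$. Exactly one summand has a pole there, so $\deg f\ge k-O(1)$. On the other hand,
\[
\log^+\left|\frac{u_i(b)}{u_i(b')}\right|_v\le g_v(a_i,b)+g_v(a_i,b')+\log^+|z_b-z_{b'}|_v+\log^+|w_b-w_{b'}|_v+2\ep.
\]
By Lemma \ref{lem:rectangles}, $\hh(f(b))\le2^{1-j}k+\log k+O(1)=o(k)$.

Now suppose that the locus is the plane. Corollary \ref{cor:siegel} gives a non-zero polynomial $S(z,w)$ over $K_0$, of degree at most $D=\lceil2\sqrt k\rceil$ and with $\hh(S)\ll D$, that vanishes at $a_1,\dots,a_k$. Then $S(b)\ne0$. Put $d_{i,v}=\max(|z_b-z_{a_i}|_v,|w_b-w_{a_i}|_v)$, and let $\|S\|_v$ be the largest absolute value of a coefficient of $S$. Taylor expansion gives
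\[
|S(b)|_v\le\min(1,d_{i,v})\,e^{O(D)\ep}\|S\|_v\max(1,|z_b|_v,|w_b|_v)^D.
\]
By the product formula, $\int_v\max_i\log^+(1/d_{i,v})\ll DH$. Also
\[
\log^+|z_b-z_{a_i}|_v^{-1}\le g_v(a_i,b)+\log^+(1/d_{i,v}).
\]
So the function $f=\sum_{i\le k}1/(z-z_{a_i})$, which has degree $k$, satisfies $\hh(f(z_b))=o(k)$. Thus $Z_b$ is small, and in the same way so is $W_b$.
\end{proof}

\section{Small points and slopes}\label{sec:small}

We now study algebraic relations between small points; the circumradius plays no part here. Fix a base $K_0$ and finitely many smooth projective curves over it, each with a chosen small point. The curves are treated as distinct even when they are isomorphic.

A point on one of these curves is \textbf{typical} if it is a companion of the chosen point. By (B2) there are typical points outside any countable field. A \textbf{frame} is a finite tuple of typical points that are algebraically independent over $K_0$. We write $\cl{\mathbf{x}}$ for the algebraic closure of $K_0(\mathbf{x})$ in $\KK$. All embeddings fix $K_0$.

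\subsection{Transfer and specialisation}

\begin{lemma}[Transfer lemma]\label{lem:transfer}
Let $\mathbf{x}=(x_1,\dots,x_e)$ be algebraically independent points on curves $M_1,\dots,M_e$. Let $\varphi:\cl{\mathbf{x}}\to\KK$ be an embedding such that each $\varphi(x_i)$ is a companion of $x_i$. Then $\hh(\varphi(y))=\hh(y)$ for every projective point $y$ over $\cl{\mathbf{x}}$. Consequently an embedding that takes a frame to a frame preserves heights, and takes typical points to typical points.
\end{lemma}

\begin{proof}
By symmetry it is enough to prove that $\hh(\varphi(y))\le\hh(y)$. Write $y=(1:y_1:\dots:y_l)$, and let $\omega_1,\dots,\omega_d$ be a basis of $K_0(\mathbf{x},y)$ over $K_0(\mathbf{x})$. Choose effective divisors $\Delta_i$ on $M_i$ such that the matrices of multiplication by $y_1,\dots,y_l$ have a common denominator, and numerators, in $\bigotimes_iH^0(M_i,\Delta_i)$. Implied constants may depend on these choices.

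Fix small $\varepsilon,\delta>0$, and choose $f_i$ as in the definition of companions. Let $k\to\infty$ through common multiples of the $\deg f_i$, and put $j=\lfloor\varepsilon k\rfloor$. Consider the $k$ functions
\begin{equation}\label{eq:basis}
f_i^t\theta,\qquad 0\le t<k/\deg f_i,
\end{equation}
where $\theta$ runs over a fixed basis of $K_0(M_i)$ over $K_0(f_i)$. They are linearly independent, and their poles are bounded by a divisor of degree $k+o(k)$. At both $x_i$ and $\varphi(x_i)$ their joint height is at most $\delta k+o(k)$. The products of one such function for each $i$ with one of the $\omega$'s form a basis of a $K_0$-space $\mathcal{V}$ of dimension $D=dk^e$. This basis and its image under $\varphi$ both have joint height $O(\delta k)$.

Let $U$ be the space of $(S_0,\dots,S_l)\in\mathcal{V}^{l+1}$ with $S_r=y_r^jS_0$ for $1\le r\le l$. After multiplication by the $j$th power of the common denominator, each $S_r-y_r^jS_0$ lies in a space of dimension at most
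\[
d\prod_i\big(k+j\deg\Delta_i+o(k)\big)=(1+O(\varepsilon))D.
\]
So $U$ has codimension at most $(l+O(\varepsilon))D$, and dimension at least $(1-O(\varepsilon))D$.

By (B1), the locus of $(\mathbf{x},y)$ has a dense set of $K_0$-points $Q$ at which the basis of $\mathcal{V}$ has height $O(\delta k)$ and $(1:y_1^j:\dots:y_l^j)$ has height at most $j\hh(y)+1$. Evaluating the equations of $U$ at such a point gives a space of linear forms. This space is the tensor product of the evaluation functional with the annihilator of $(1,y_1^j,\dots,y_l^j)(Q)$, so its height is at most $j\hh(y)+O(\delta k)$.

Take $D$ of these points at which evaluation on $\mathcal{V}$ is injective. They impose $lD$ independent conditions, and so $O(\varepsilon D)$ further points suffice to cut out $U$. Hence
\[
\hh(U)\le(1+O(\varepsilon))D\big(j\hh(y)+O(\delta k)\big).
\]
By Theorem \ref{thm:siegel}, $U$ has a non-zero element whose coefficient vector has height at most $(1+O(\varepsilon))j\hh(y)+O(\delta k)$. It has $S_0\ne0$, and therefore
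\[
j\hh(\varphi(y))=\hh(\varphi S_0:\dots:\varphi S_l)\le(1+O(\varepsilon))j\hh(y)+O(\delta k).
\]
Divide by $j$, and let $k\to\infty$, then $\delta\to0$, and then $\varepsilon\to0$.

The case $e=1$ shows that any two typical points on one curve are companions. The last assertion follows.
\end{proof}

We will also apply the lemma to embeddings of subfields of $\cl{\mathbf{x}}$, since these always extend. The next result deals with non-generic points.

\begin{lemma}[Specialisation lemma]\label{lem:special}
Let $F=\cl{\mathbf{u}}$ for a frame $\mathbf{u}$. Let $x'\in M$ and $t'\in M'$ be typical points, not defined over $F$, that are algebraically dependent over $F$. Let $(x,t)$ be an $F$-point of their locus over $F$. If $x$ is typical and $t\notin M'(K_0)$, then $t$ is typical.
\end{lemma}

\begin{proof}
By Riemann--Roch there is a rational function $\psi$ on $M\times M$ over $K_0$ such that, for generic $y$, the function $\psi(y,\cdot)$ has a pole at $y$ and no other. Choose $\psi'$ in the same way for $M'$. We first show that for any frame $(y,y_1,\dots,y_k)$ on $M$,
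\begin{equation}\label{eq:quiet}
\hh\big(1:\psi(y,y_1):\dots:\psi(y,y_k)\big)=o(k).
\end{equation}
The same then holds for $\psi'$. By the transfer lemma the left side depends only on $k$, so we are free to choose the frame.

Fix $\delta>0$. By \eqref{eq:basis} there are linearly independent $\theta_1,\dots,\theta_D\in K_0(M)$, with $D$ even and $1+\log D\le\delta D$, whose joint height at any typical point is at most $\delta D$. Choose $y_1,\dots,y_k$ and divide them into $\lceil2k/D\rceil$ batches of size at most $D/2$. By Corollary \ref{cor:siegel}, each batch lies in the zero set of a non-zero combination $S$ of the $\theta_l$ whose coefficient vector has height $O(\delta D)$. Now choose $y$ generic over all this data, so that $S(y)\ne0$.

Let $r$ be the degree of $\psi=\psi(y,\cdot)$. The function $\theta_l-\theta_l(y)$ vanishes at the only pole of $\psi$. It therefore satisfies a monic equation of degree $r$ whose other coefficients are rational functions of $1/\psi$, defined over $K_0(y)$, that vanish at $0$. So there are numbers $\gamma_v\ge0$, with $\int_v\gamma_v\ll_\delta H$ independently of $k$, such that
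\[
|\psi(y,y_i)|_v>e^{\gamma_v}\quad\Longrightarrow\quad|\theta_l(y_i)-\theta_l(y)|_v\le e^{\gamma_v}|\psi(y,y_i)|_v^{-1/r}\quad\text{for all }l.
\]
If $S(y_i)=0$, it follows that
\[
\log^+|\psi(y,y_i)|_v\le r\gamma_v+r\log\frac{D^{\ep}\|S\|_v\max_l(1,|\theta_l(y)|_v)}{|S(y)|_v}.
\]
The last logarithm is non-negative and has integral $O(\delta DH)$. Summing it over the batches bounds the left side of \eqref{eq:quiet} by $O_\delta(1)+O(\delta k)$. This proves \eqref{eq:quiet}.

Let $L$ be the Galois closure of $F(x',t')$ over $F(t')$, and let $x^{(1)},\dots,x^{(d)}$ be the conjugates of $x'$. At any place of $L/F$ where $t'$ specialises to $t$, some $x^{(j)}$ specialises to $x$. Hence $\psi'(t,t')$ is integral over the ring generated by $F$ and the $\psi(x,x^{(j)})$.

Let $t_0$ be the chosen point of $M'$. Use (B2), over $F(t_0)$, to choose typical points $t_1,\dots,t_k\in M'$. Let $\varphi_i:L\to\KK$ fix $F$ and send $t'$ to $t_i$. The integral equation gives
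\[
\log^+|\psi'(t,t_i)|_v\ll\gamma_v'+\sum_{j\le d}\log^+|\psi(x,\varphi_ix^{(j)})|_v,
\]
where $\gamma'_v$ and the implied constant do not depend on $i$ or $k$, and $\int_v\gamma_v'\ll H$. For each $j$, the transfer lemma shows that $(x,\varphi_1x^{(j)},\dots,\varphi_kx^{(j)})$ is a frame. So by \eqref{eq:quiet} the numbers $\psi'(t,t_i)$ have joint height $o(k)$. So do the numbers $\psi'(t_0,t_i)$.

The function $f=\sum_i\psi'(\cdot,t_i)$ has a pole at each $t_i$. Thus $\deg f\ge k$, while $f(t)$ and $f(t_0)$ have height $o(k)$. By the last part of (B2), there is a function over $K_0$ with the same properties. Hence $t$ is a companion of $t_0$.
\end{proof}

\subsection{Slopes}

Fix a non-constant coordinate function over $K_0$ on each curve. A derivation is applied to a point by applying it to the coordinate.

An \textbf{arrow} from $x$ to $y$ consists of a frame $(x,\mathbf{t})$ and a typical point $y$ that is defined over $\cl{x,\mathbf{t}}$, but over neither $\cl{x}$ nor $\cl{\mathbf{t}}$. Its \textbf{slope} is the derivative $m=\partial y/\partial x\ne0$, taken with $\mathbf{t}$ held constant. A curve is \textbf{flat} if there is a frame $(x,\mathbf{u})$, with $x$ on that curve, such that $\cl{x,\mathbf{u}}\setminus\cl{\mathbf{u}}$ has an element of height zero.

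\begin{lemma}[Slopes lemma]\label{lem:slopes}
If none of the curves is flat, then the slope of every arrow from $x$ to $y$ is the product of an element of $\cl{x}$ and an element of $\cl{y}$.
\end{lemma}

\begin{proof}
Delete a suitable entry of $\mathbf{t}$ to obtain $\mathbf{s}$ such that $(x,y,\mathbf{s})$ is a frame and $\cl{x,y,\mathbf{s}}=\cl{x,\mathbf{t}}$. Call this field $L$.

\emph{Step 1: $m\in\cl{x,y}$.} Suppose not. Then there is an entry $t$ of $\mathbf{s}$ such that $m\notin F=\cl{x,y,\mathbf{s}\setminus t}$. Choose a typical point $t_1$ on the same curve as $t$ and not defined over $L$. Put $L_1=\overline{L(t_1)}$. Let $\varphi_1:L\to L_1$ fix $F$ and send $t$ to $t_1$, and put $m_1=\varphi_1(m)$. Since $L=\overline{F(m)}$, there is also an embedding $\varphi_2:L\to L_1$ that fixes $F$ and has $\varphi_2(m)=m_1^2/m$. We will show that $t_2=\varphi_2(t)$ is typical.

For a power series $U\in XL_1[[X]]$, let $x[U]$ be the point over $L_1[[X]]$ that reduces to $x$ and whose coordinate exceeds that of $x$ by $U$. Define $y[U]$ likewise. Taylor expansion with respect to $\partial/\partial x$ is an embedding $L\to L[[X]]$. It fixes $\mathbf{t}$ and sends $(x,y)$ to $(x[X],y[\Gamma])$, where $\Gamma=mX+\cdots$. Let $\Gamma_1$ be obtained by applying $\varphi_1$ to the coefficients of $\Gamma$, and put
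\[
\Gamma'=\Gamma_1\circ\Gamma^{-1}\circ\Gamma_1=\varphi_2(m)X+\cdots.
\]
These series all lie in the algebraic closure $\Omega$ of $L_1(X)$ in $L_1((X))$. Embed $\Omega$ in $\KK$ over $L_1$ in such a way that $x[X]$ is typical.

Let $U\in\Omega$ be non-zero with $U(0)=0$. Substituting $U$ for $X$ gives embeddings of $L=\cl{x,\mathbf{t}}=\cl{y,\mathbf{t}}$ that send $(x,y,\mathbf{t})$ to $(x[U],y[\Gamma(U)],\mathbf{t})$ and to $(x[U],y[\Gamma_1(U)],\varphi_1\mathbf{t})$. So by the transfer lemma, if one of $x[U]$, $y[\Gamma(U)]$, $y[\Gamma_1(U)]$ is typical then all three are. Taking $U=X$, and then $U=\Gamma^{-1}\circ\Gamma_1$, shows that $y[\Gamma]$ and $y[\Gamma']$ are typical.

For $U\in XL_1[[X]]$ the formula
\[
\Phi(\alpha)=\sum_{j\ge0}\varphi_2\!\left(\frac{d^j\alpha}{dm^j}\right)\frac{U^j}{j!},
\]
with derivatives taken over $F$, defines an embedding $L\to L_1[[X]]$. It fixes $F$, and it extends to an embedding of $L[[X]]$ that fixes $X$. We have $\Phi(\Gamma)=(\varphi_2(m)+U)X+X^2(\cdots)$. So the coefficients of $U$ can be chosen one at a time to make $\Phi(\Gamma)=\Gamma'$.

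The series $\Gamma$ is algebraic over $L(X)$. It is not algebraic over $F(X)$, since its coefficient $m$ is not in $F$. Hence $(x,y,\mathbf{s}\setminus t,x[X],y[\Gamma])$ is a frame over which $t$ is algebraic. The embedding $\Phi$ takes this frame to a frame, so $\Phi(t)$ is typical. Setting $X=0$ specialises $(x[X],\Phi(t))$ to $(x,t_2)$ over $L_1$. Either $\Phi(t)=t_2$, or the specialisation lemma applies. In both cases $t_2$ is typical.

Both $m_1$ and $m_1^2/m$ are transcendental over $L$. So there is an embedding that fixes $L$ and extends $\varphi_2\varphi_1^{-1}$. It sends $t_1$ to $t_2$, and $m_1/m$ to $(m_1/m)^2$. By the transfer lemma these two numbers have the same height, and so $\hh(m_1/m)=0$. Thus the curve containing $t_1$ is flat, a contradiction.

\emph{Step 2: separating the variables.} Choose a frame $(x,y,\mathbf{s},x_1,y_1,\mathbf{s}_1,\mathbf{s}_2)$, with the new entries on the same curves as their namesakes. Send $(x,y,\mathbf{s})$ to $(x_1,y,\mathbf{s}_1)$ and to $(x,y_1,\mathbf{s}_2)$. By the transfer lemma this gives an arrow from $x_1$ to $y$ and an arrow from $x$ to $y_1$. Denote their parameters by $\mathbf{t}_1,\mathbf{t}_2$ and their slopes by $m',m''$.

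The tuple $(x_1,\mathbf{t}_1,\mathbf{t},\mathbf{t}_2)$ has the same length and the same algebraic closure as the chosen frame, so it is a frame. It defines an arrow from $x_1$ to $y_1$, whose slope is $m'm''/m$ by the chain rule. By Step 1,
\[
m'\in\cl{x_1,y},\qquad m''\in\cl{x,y_1},\qquad m'm''/m\in\cl{x_1,y_1}.
\]
So $m$ is the product of an element of $\cl{x_1,y}$ and an element of $\cl{x,x_1,y_1}$. Specialising $x_1$ and $y_1$ to general $K_0$-points, over $\cl{x,y}$, completes the proof.
\end{proof}

\section{Derivations and the circumradius}\label{sec:derivations}

The two lemmas in this section correspond to the two alternatives left by the slopes lemma. They involve no heights.

Let $K$ be an algebraically closed field of characteristic zero. Let $T_0$ and $T=(b,c)$ have the same locus over $K$, and suppose that they satisfy properties 1 and 2 of the pairs lemma with $K$ in place of $K_0$. Put $F=\overline{K(T_0)}$ and $L=\overline{F(T)}$. Among the factors of $T$ choose a transcendence basis of $L/F$. Let $\delta_1,\dots,\delta_e$ be the corresponding partial derivatives and let $F_i$ be the kernel of $\delta_i$. Then $\bigcap F_i=F$. Lines are now taken in the $(Z,W)$-plane.

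The locus of $b$ is not a line, so $p/q\notin\overline{K(c)}$. Since $(W_cp-Z_cq)^2=\rho pq$, it follows that $\rho\notin K$.

For any derivation $\partial$ of $L$ write $\partial\log f=\partial f/f$, and put $\sigma=\partial\log(N/q)$ and $\tau=\partial\log(N/p)$. Then $\sigma+\tau=\partial\log\rho$ and $\sigma-\tau=\partial\log(p/q)$. Differentiating $N=W_bp-Z_bq$ gives
\begin{equation}\label{eq:velocity}
(\partial Z_b-\sigma Z_b)\,q=(\partial W_b-\tau W_b)\,p.
\end{equation}
Equivalently, with $J_b=W_bp+Z_bq$,
\begin{equation}\label{eq:sigma}
\sigma J_b=q\,\partial Z_b-p\,\partial W_b+W_b\,p\,\partial\log\rho.
\end{equation}
Both identities also hold with the subscript $c$ in place of $b$, and $J_b-J_c=2pq$.

The equation $J_c=0$ says that $b$ lies on the line
\[
\Pi_c:\quad W_cZ+Z_cW=2Z_cW_c,
\]
which passes through $c$. As $c$ lies on no line or circle over $K$, this line has two properties.
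\begin{enumerate}
\item[(L1)] It contains no point of the projective plane that is independent of $c$ over $K$.
\item[(L2)] If the locus of $c$ is a curve, then $\Pi_c$ is not tangent to it at $c$. (Otherwise $ZW$ would be constant on that curve.)
\end{enumerate}

\begin{lemma}[Non-splitting lemma]\label{lem:split}
There are distinct factors $x,y$ of $T$ and an index $i$ such that $\delta_ix$ and $\delta_iy$ are non-zero, and their ratio is not a product of elements of $\overline{K(x)}$ and $\overline{K(y)}$.
\end{lemma}

\begin{proof}
The locus of $b$ has a finite point $b^*\ne c$ on $\Pi_c$, with both coordinates transcendental over $K$. If the locus is the plane, take a generic point of $\Pi_c$. If it is a curve, it has degree at least two, and the claim follows from (L1), (L2) and B\'ezout's theorem.

Choose a valuation of $L$ that is trivial on $\overline{K(c)}$ and specialises $b$ to $b^*$. It is trivial on $\overline{K(x)}$ for every factor $x$. The elements $p$, $q$ and $J_b$ are units, and $J_c\equiv0$ modulo the maximal ideal.

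Suppose that the lemma is false. Then each $\delta_i$ has a non-zero multiple $\partial$ for which each of $\partial Z_b,\partial W_b,\partial Z_c,\partial W_c$ is either zero or a unit. Since $\partial\rho=0$, identity \eqref{eq:sigma} shows that $\sigma$ is integral. The same identity for $c$ then gives $q\,\partial Z_c\equiv p\,\partial W_c$. As $J_c\equiv0$, this means that
\[
W_c\,\partial Z_c+Z_c\,\partial W_c\equiv0.
\]
Either both terms vanish, or both are units. In the second case their ratio lies in $\overline{K(c)}$, and so the congruence is an equality. Hence $\delta_i(Z_cW_c)=0$ for every $i$. This gives $Z_cW_c\in F$, contrary to property 2.
\end{proof}

\begin{lemma}[Rigidity lemma]\label{lem:rigid}
Let $\partial$ be a derivation of $L$ with $\partial K\subseteq K$. Suppose that the curve of each factor carries a non-constant function $\lambda$ over $K$ whose values at that factor of $T$, and at the corresponding factor of $T_0$, are killed by $\partial$. Then $\partial(Z_b/Z_c)=0$.
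\end{lemma}

\begin{proof}
Let $x_1,\dots,x_d$ be the factors of $T$, let $Y$ be the product of their curves, and let $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_d)$ be the values of the given functions at $T$. The fields $K(x_j)$, $F$ and $F_i$ are stable under $\partial$. Let $k$ be the kernel of $\partial$ in $L$. We use the standard fact that a $\partial$-stable subfield is linearly disjoint from $k$ over their intersection \cite[II.1]{Ko}.

\emph{Step 1: places.} We claim that every place $\mathfrak{p}$ of the one-variable function field $F_i(T)/F_i$ has one of the following properties.
\begin{enumerate}
\item[(a)] $\partial\log f$ is regular at $\mathfrak{p}$ for all non-zero $f\in F_i(T)$.
\item[(b)] The centre of $\mathfrak{p}$ on the $K$-variety $Y$ has codimension at most one.
\end{enumerate}
Suppose that some $\lambda_j\notin F_i$ takes a value in $k\cup\{\infty\}$ at $\mathfrak{p}$. Then there is a non-zero $u$ that vanishes at $\mathfrak{p}$ and has $\partial u=0$. The completion is $F_i((u^{1/r}))$ for some $r$, and $\partial$ acts on expansions coefficient by coefficient. This gives (a).

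Otherwise the residue $\boldsymbol\lambda^*$ of $\boldsymbol\lambda$ is finite and does not lie in $k^d$. Put $k_0=k\cap K$. The locus of $\boldsymbol\lambda$ over $F_i$ is a curve. By linear disjointness it is defined over a finitely generated extension $\kappa\subseteq k$ of $k_0$, and $\boldsymbol\lambda^*$ is a generic point of it over $\kappa$. Therefore
\[
\td\big(\kappa/k_0(\boldsymbol\lambda^*)\big)=\td\big(\kappa/k_0(\boldsymbol\lambda)\big)=\td(\kappa/k_0)+1-d.
\]
Since $\td(\kappa/K)=\td(\kappa/k_0)$, we obtain
\[
\td(\boldsymbol\lambda^*/K)\ge\td(\kappa/K)-\td\big(\kappa/K(\boldsymbol\lambda^*)\big)\ge d-1,
\]
which is (b).

\emph{Step 2: $\sigma,\tau\in F$.} Suppose that $\sigma\in K(T)$ has a pole at $\mathfrak{p}$. By Step 1, the centre of $\mathfrak{p}$ is a prime divisor $\Delta$ of $Y$. At least one of $b,c$ is generic in its own locus along $\Delta$, and by symmetry we may suppose that $c$ is. Then $Z_c$ and $W_c$ are units, and their derivatives are regular. Also $\partial\log\rho\in F$ is regular. So \eqref{eq:sigma} for $c$ forces $p/q\equiv-Z_c/W_c$.

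Thus the residue of $b$ in the projective plane lies on $\Pi_c$. If $b$ were not generic along $\Delta$, its residue would be independent of that of $c$, contrary to (L1). So $b$ is generic too, and $p/q\equiv-Z_b/W_b$. Now $(J_b-J_c)/q=2p$ shows that $b\equiv c$. Since $\Delta$ is a divisor, $b$ and $c$ have the same curve as their locus and $\Delta$ is the diagonal. Then $p/q$ reduces to the tangent direction, contrary to (L2).

Hence $\sigma$ has no poles, and so $\sigma\in F_i$ for every $i$. Thus $\sigma\in F$, and $\tau=\partial\log\rho-\sigma\in F$.

\emph{Step 3: the motion of $b$.} Put $V=\partial Z_b-\sigma Z_b$ and $V'=\partial W_b-\tau W_b$. If either point has a curve as its locus, we may suppose that $b$ does. We claim that $V=V'=0$. Otherwise both are non-zero and $V/V'=p/q$, by \eqref{eq:velocity}.

Suppose that the locus of $b$ is a curve. Then $p/q\in F(b)$, and so
\[
1+4Z_bW_b/\rho=(J_b/N)^2
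\]
is a square in $F(b)$. But $ZW$ is a non-constant function over $K$ on that curve, and $\rho\notin K$, so the left side has simple zeros. This is a contradiction.

Now suppose that both loci are the plane. Write $\partial Z_b=\xi(Z_b)$ with $\xi\in K(Z)$, and choose $i$ with $Z_b\notin F_i$. Given $Z_0\in K\cup\{\infty\}$, take a place of $F_i(T)/F_i$ at which $Z_b$ has the value $Z_0$. In case (a), $\xi$ is regular at $Z_0$ if $Z_0$ is finite, and $\xi/Z$ is regular there if $Z_0=\infty$. In case (b), the centre is the divisor $Z_b=Z_0$. Then $Z_0\ne\infty$, since $\rho$ has a pole along $Z_b=\infty$. Moreover $p$ and $q$ are units, so $\xi$ is regular at $Z_0$ by \eqref{eq:velocity}. Hence $\xi$ is a polynomial of degree at most one. The same holds for $W_b$, so
\[
\partial Z_b=\alpha Z_b+\beta,\qquad \partial W_b=\alpha'W_b+\beta',\qquad\alpha,\beta,\alpha',\beta'\in K.
\]
Thus $V=(\alpha-\sigma)Z_b+\beta$ and $V'=(\alpha'-\tau)W_b+\beta'$, and
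\begin{equation}\label{eq:tangent}
\rho\,VV'=(W_bV-Z_bV')^2.
\end{equation}
If $\beta=0$ then \eqref{eq:tangent} gives $Z_b\in F(W_b)$. So $\beta\ne0$, and likewise $\beta'\ne0$.

In the identity $\partial\log V-\partial\log V'=\sigma-\tau$, the two terms on the left are fractional linear functions over $F$ of $Z_b$ and of $W_b$ respectively. By property 2 both functions are constant. Evaluating them at $0$ gives
\[
(\alpha-\sigma+\partial\log\beta)-(\alpha'-\tau+\partial\log\beta')=\sigma-\tau.
\]
So $\sigma-\tau=\partial\log p-\partial\log q$ lies in $K$. Now $\partial\log p\in K(Z_b,Z_c)$ and $\partial\log q\in K(W_b,W_c)$, so each of them lies in $K$. Comparing coefficients of $Z_b$ and $W_b$ shows that they equal $\alpha$ and $\alpha'$. Therefore $\alpha-\sigma=\alpha'-\tau$; call this number $\chi$.

Equation \eqref{eq:tangent} becomes $\rho VV'=(\beta W_b-\beta'Z_b)^2$. If $\chi=0$, this puts $b$ on a line over $F$. If $\chi\ne0$, it reads $\chi^2\rho VV'=(\beta V'-\beta'V)^2$. Then $V/V'\in F$, and again $b$ is on a line over $F$. This contradiction proves the claim.

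\emph{Step 4: conclusion.} We now have $\sigma=\partial\log Z_b\in F\cap\overline{K(Z_b)}=K$, and likewise $\tau\in K$. Since $p/q\notin K(c)$, identity \eqref{eq:velocity} for $c$ forces $\partial Z_c=\sigma Z_c$. Hence $\partial(Z_b/Z_c)=0$.
\end{proof}

\section{Proving Theorems \ref{thm:pinned} and \ref{thm:main}}\label{sec:proofs}

We can now put the pieces together.

\subsection{Proof of Theorem \ref{thm:pinned}}

Suppose that the theorem is false, and take $K_0$, $T_0$ and $T=(b,c)$ from the pairs lemma. Apply Section \ref{sec:small} to the curves of the factors of $T$, with those factors as the chosen points. The factors of $T_0$ have the same types, so they are typical.

Apply the non-splitting lemma with $K=K_0$. The factors of $T_0$, together with the basis elements killed by $\delta_i$, form a frame $\mathbf{t}$ with $\cl{\mathbf{t}}=F_i$. This defines an arrow from $x$ to $y$ with slope $\delta_iy/\delta_ix$. By the slopes lemma, one of the curves is flat.

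We claim that all of them are flat. By the transfer lemma, the frame in the definition of flatness can be replaced by any frame on the same curves. It follows that if $(x,\mathbf{t})$ and $(y,\mathbf{t})$ are frames with the same algebraic closure, then flatness passes from the curve of $x$ to the curve of $y$. Now $p/q\in\overline{F(c)}$, while $b$ lies on no line over $F$. So $b$ and $c$ are dependent over $F$, and some minimal set of factors that is dependent over $F$ contains a factor of each. The curves of these two factors are therefore both flat or both not flat. Finally, if $b$ or $c$ has two factors, then complex conjugation exchanges them. It preserves heights and takes the algebraic closure of a frame to the algebraic closure of a frame, so it preserves flatness. This proves the claim.

We can therefore choose a frame $\mathbf{u}$, independent of $(T_0,T)$, such that $K=\cl{\mathbf{u}}$ has the following property. For each factor $x$ of $T$, there is $\lambda_x\in\overline{K(x)}\setminus K$ with $\hh(\lambda_x)=0$. The hypotheses of Section \ref{sec:derivations} still hold over $K$, and we use its notation for this field.

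\emph{Case 1: $H$ is bounded along the ultrafilter.} Let $x,y$ be distinct factors with $\delta_ix,\delta_iy\ne0$. The locus of $(\lambda_x,\lambda_y)$ over $F_i$ is a curve. By the transfer lemma, replacing $x$ by other typical points produces infinitely many points on this curve with $\hh=0$. As $H$ is bounded, the ordinary heights of these points tend to zero. By Theorem \ref{thm:BZ} the curve is a coset of a subtorus. Hence $\delta_i\log\lambda_y$ is a rational multiple of $\delta_i\log\lambda_x$. So $\delta_iy/\delta_ix$ is a product of elements of $\overline{K(x)}$ and $\overline{K(y)}$, contrary to the non-splitting lemma.

\emph{Case 2: $H\to\infty$.} Now the elements of height zero form an algebraically closed subfield $\KK_0$ of $\KK$. The conjugates of $\lambda_x$ over $K(x)$ lie in $\KK_0$, by the transfer lemma. Replacing $\lambda_x$ by a suitable coefficient of its minimal polynomial, we may assume that it is the value at $x$ of a non-constant function over $K$. The value of that function at the corresponding factor of $T_0$ also has height zero.

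Let $\boldsymbol\lambda$ be the tuple of all these values, for both $T$ and $T_0$. Then $L=\overline{K(\boldsymbol\lambda)}$. By the transfer lemma, the locus of $\boldsymbol\lambda$ over $K$ has $\KK_0$-points that are generic over any given countable field. So its $\KK_0$-points are Zariski dense, and its field of definition $k_1$ is contained in $K\cap\KK_0$.

The fields $K$ and $k_1(\boldsymbol\lambda)$ are linearly disjoint over $k_1$. A transcendence basis of $K/k_1$ is therefore also a transcendence basis of $L/k_1(\boldsymbol\lambda)$. The corresponding partial derivatives preserve $K$ and kill $\boldsymbol\lambda$. By the rigidity lemma they all kill $Z_b/Z_c$. So $Z_b/Z_c$ is algebraic over $k_1(\boldsymbol\lambda)$, and hence has height zero. But $\hh(Z_b/Z_c)>0$ by property 2 of the rectangles lemma. This contradiction proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:main}}

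The lower bound follows from Theorem \ref{thm:pinned}. For the upper bound we recall the construction of \cite{EFPR}. Let $d=\lceil\sqrt{\log n}\rceil+2$ and $m=\lceil(dn)^{1/(d-2)}\rceil$. The squared norm takes at most $dm^2$ values on $\{1,\dots,m\}^d$, so some sphere contains $n$ points of this grid. Let $P$ be their image under a generic linear map to $\mathbb{R}^2$.

No three points of a sphere are collinear, so the same is true of $P$. Four affinely independent points can be sent to any four points of the plane, up to translation, so their generic image is not concyclic. For four coplanar points, the quadratic parts of the conics through them span at most two dimensions, and a generic pullback of $x^2+y^2$ is not among them. So $P$ is in general position.

Finally, $|P-P|\le(2m)^d\le ne^{O(\sqrt{\log n})}$. The circumradius of $abc$ is determined by $b-a$ and $c-a$, and so $r(n)\le|P-P|^2\le n^2e^{O(\sqrt{\log n})}$. \qed

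\begin{thebibliography}{99}

\bibitem{BDHS} I. Ben Yaacov, P. Destic, E. Hrushovski and M. Szachniewicz. Globally valued fields: foundations. Preprint, 2024.

\bibitem{BRW} K. Bhowmick, O. Roche-Newton and A. Warren. Point sets determining few angles are almost contained in a line or circle. arXiv:2609.15270, 2026.

\bibitem{Bl} T. F. Bloom. Erd\H{o}s problems, Problem 831. \texttt{www.erdosproblems.com/831}.

\bibitem{BG} E. Bombieri and W. Gubler. \emph{Heights in Diophantine Geometry}. Cambridge University Press, 2006.

\bibitem{BZ} E. Bombieri and U. Zannier. Algebraic points on subvarieties of $\mathbb{G}_m^n$. \emph{Internat. Math. Res. Notices}, 1995:333--347.

\bibitem{DP} S. David and P. Philippon. Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores. \emph{Ann. Scuola Norm. Sup. Pisa}, 28:489--543, 1999.

\bibitem{Er} P. Erd\H{o}s. Some problems on elementary geometry. \emph{Austral. Math. Soc. Gaz.}, 2:2--3, 1975.

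\bibitem{EFPR} P. Erd\H{o}s, Z. F\"uredi, J. Pach and I. Z. Ruzsa. The grid revisited. \emph{Discrete Math.}, 111:189--196, 1993.

\bibitem{FS} J. Fox and B. Sudakov. Dependent random choice. \emph{Random Structures Algorithms}, 38:68--99, 2011.

\bibitem{GK} L. Guth and N. H. Katz. On the Erd\H{o}s distinct distances problem in the plane. \emph{Ann. of Math.}, 181:155--190, 2015.

\bibitem{HZ} E. Hrushovski and B. Zilber. Zariski geometries. \emph{J. Amer. Math. Soc.}, 9:1--56, 1996.

\bibitem{Ko} E. R. Kolchin. \emph{Differential Algebra and Algebraic Groups}. Academic Press, 1973.

\bibitem{MR} L. Mart\'inez and E. Rold\'an-Pensado. Points defining triangles with distinct circumradii. arXiv:1402.6276, 2014.

\bibitem{OAI} OpenAI. The weak pinned planar distance theorem. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms}, 2012.

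\bibitem{Ru} M. Rudnev. On the number of classes of triangles determined by $N$ points in $\mathbb{R}^2$. arXiv:1205.4865, 2012.

\bibitem{SUZ} L. Szpiro, E. Ullmo and S. Zhang. \'Equir\'epartition des petits points. \emph{Invent. Math.}, 127:337--347, 1997.

\bibitem{Yu} X. Yuan. Big line bundles over arithmetic varieties. \emph{Invent. Math.}, 173:603--649, 2008.

\bibitem{Zh} S. Zhang. Positive line bundles on arithmetic varieties. \emph{J. Amer. Math. Soc.}, 8:187--221, 1995.

\end{thebibliography}

\end{document}
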